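\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\TCH}{\mathrm{TCH}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\MSm}{\mathsf{MSm}}
\newcommand{\Sm}{\mathsf{Sm}}
\newcommand{\ch}{\mathsf{ch}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\proAb}{(\text{\upshape pro-}\mathsf{Ab})_{\Q}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\Nil}{Nil}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator*{\colim}{colim}

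\begin{document}

\title{A motivic spectral sequence with modulus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a spectral sequence from the higher Chow groups with modulus of Binda-Saito which, over the pro system of multiples of the modulus, converges to relative $K$-theory in non-negative degrees. It follows that the Chern character with modulus is a pro isomorphism up to isogeny. Applications to henselian dvr and to additive higher Chow groups are given.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Cycles with modulus \cite{BE,BS} are meant to do for relative $K$-theory what Bloch's cycles \cite{Bl86} do for the $K$-theory of smooth varieties. Iwasa and Kai \cite{IK} connected the two sides in all non-negative degrees, by Chern classes with values in Nisnevich motivic cohomology with modulus. We show here that the two sides agree once the multiplicity of the modulus is allowed to grow.

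A \emph{modulus pair} $(X,D)$ consists of an equidimensional scheme $X$ of finite type over a field $k$ and an effective Cartier divisor $D$ with $X^\circ:=X\setminus D$ smooth. Let $\tau$ be the Zariski or the Nisnevich topology; when $X$ is affine we also allow the trivial topology. Put
\[
\CH^i_\tau(X|D,n):=H^{-n}_\tau(X,z^i(-|D,\bullet)).
\]
In the Nisnevich case this is $H^{2i-n}_{\M,\mathrm{Nis}}(X|D,\Z(i))$, and in the trivial case it is $\CH^i(X|D,n)$.

\begin{theorem}{\upshape (Theorems \ref{thm:ss}, \ref{thm:ch}, \ref{thm:classes})}\label{main}
Let $(X,D)$ be any modulus pair.
\begin{enumerate}[label=\upshape(\roman*)]
\item There are a spectrum $K^\tau(X|D)$ and a strongly convergent spectral sequence, both functorial in $(X,D)$,
\[
E_2^{p,q}=\CH^{-q}_\tau(X|D,-p-q)\Longrightarrow K^\tau_{-p-q}(X|D).
\]
\item For $n\ge0$ there are natural maps $K_n(X,D)\to K^\tau_n(X|D)$, and they induce an isomorphism of pro abelian groups
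\[
\{K_n(X,mD)\}_m\xrightarrow{\ \simeq\ }\{K_n^\tau(X|mD)\}_m .
\]
\item For $n\ge0$ there are natural Chern classes $K_n(X,D)\to\CH^i_\tau(X|D,n)$. The Chern character
\[
\{K_n(X,mD)\}_{m,\Q}\longrightarrow\{\CH^*_\tau(X|mD,n)\}_{m,\Q}
\]
is an isomorphism in the category $\proAb$ of pro abelian groups up to isogeny.
\end{enumerate}
\end{theorem}

Nothing is assumed about the characteristic of $k$ or the singularities of $X$ and $D$ along $D$. For a fixed modulus the map in (ii) need not be surjective, even rationally (Remark \ref{rem:sharp}).

The closest earlier comparisons concern $K_0$ of affine pairs \cite{IK2}, and zero-cycles and the Milnor range \cite{RS,Bi,GK}. Gupta and Krishna \cite[\S1]{GK} single out the construction of a spectral sequence as an open problem. The spectral sequences of Krishna-Pelaez \cite{KPe} for relative homotopy $K$-theory and of Elmanto-Morrow \cite{EM} for singular schemes start from groups which are not defined by cycles with modulus.

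We give two applications. The first was expected in \cite[\S4.2]{IK}, and the second answers \cite[Question 1.6]{GK} in characteristic zero.

\begin{theorem}{\upshape (Theorems \ref{thm:dvr}, \ref{thm:additive})}
Suppose that $k$ has characteristic zero.
\begin{enumerate}[label=\upshape(\roman*)]
\item If $X$ is the henselization of a smooth curve at a closed point $D$, then $\{\ker(\CH^*(X|mD,n)\to\CH^*(X,n))\}_{m,\Q}=0$.
\item If $R$ is a regular semi-local ring essentially of finite type over $k$, then $\{\TCH^p(R,n;m)\}_m=0$ for $p\ne n$.
\end{enumerate}
\end{theorem}

We treat the modulus condition as a condition on supports, which makes sense for any cohomology theory. For motivic cohomology this recovers the Binda-Saito complex (\S\ref{sec:cycles}). The key point is that the subdivisions of Bloch and Levine \cite{Bl94,Le01} can be deformed so as to respect a modulus. For $K$-theory it leads to the rescaled simplices of Kerz-Saito-Tamme \cite{KST} (\S\ref{sec:K}), from whom we take the idea of using pro homotopy invariance. They prove this invariance assuming a resolution of singularities; Appendix \ref{app:NK} does without one in our setting.

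Our Chern classes are constructed differently from those of \cite{IK}. Both restrict to the usual ones on $X^\circ$, but we do not prove that they coincide in general. Nor do we give an integral comparison with the complexes of \cite{EM}.

\section{Cohomology theories with modulus}\label{sec:theories}

In this section we attach a theory on modulus pairs to every cohomology theory on smooth schemes. As in \cite{IK}, morphisms $(X',D')\to(X,D)$ in the category $\MSm$ are the morphisms $X'\to X$ carrying the subscheme $D'$ into $D$. We work in the $\infty$-category of spectra, and regard complexes as Eilenberg-MacLane spectra. Until \S\ref{sec:applications}, $X=\Spec A$ is affine of dimension $d$, and $I$ is the ideal of $D$.

\subsection{The modulus condition}

A \emph{box} is a product $T=T_1\times\dots\times T_r$ of affine spaces over $k$, together with this decomposition. The cube $\square^n$ has $n$ factors $\mathbb A^1$, each with faces $0,1$. The simplex $\Delta^p$ counts as one factor. Let $L(T)\subset k[T]$ be the span of the products $\ell_1\cdots\ell_r$, where $\ell_j$ is a polynomial of degree $\le1$ on $T_j$.

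\begin{definition}
Let $R(T)\subset A[T]$ be the $A$-subalgebra generated by $I\cdot L(T)$, and $J(T)\subset R(T)$ the ideal generated by $I\cdot L(T)$. A subset of $X^\circ\times T$ \emph{has modulus $D$} if some element of $1+J(T)$ vanishes on it. We add a subscript $m$ to $R$ and $J$ when $D$ is replaced by $mD$.
\end{definition}

The elements of $1+J(\square^n)$ are admissible polynomials in the sense of \cite[\S4]{BS}.

\begin{lemma}\label{lem:val}
An integral closed subscheme $V\subset X^\circ\times T$ has modulus $D$ if and only if $v(I)+v(L(T))\le0$ for every valuation $v$ of $k(V)$ which is non-negative on $A$. Here $v$ of a set means the minimum. For $T=\square^n$, this is the modulus condition of Binda-Saito.
\end{lemma}
\begin{proof}
Let $R'$ be the image of $R(T)$ in $k(V)$. Then $V$ fails to have modulus $D$ exactly when $J(T)R'\ne R'$. This happens exactly when some valuation is non-negative on $R'$ and positive on $J(T)$, that is, non-negative on $A$ and positive on $I\cdot L(T)$.

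For $T=\square^n$ the inequality reads $v(I)\le\sum_j\max(0,-v(t_j))$. The valuations in question are those with a center on the normalized closure of $V$ in $X\times(\mathbb P^1)^n$. So it says that $D\le\sum_j\{t_j=\infty\}$ on that scheme.
\end{proof}

Call an $X^\circ$-morphism $\varphi\colon X^\circ\times T'\to X^\circ\times T$ \emph{admissible} if $\varphi^*(I\cdot L(T))\subset J(T')$. Then $\varphi^*J(T)\subset J(T')$, so inverse images preserve the modulus condition. We need two kinds of admissible morphisms:
\begin{enumerate}[(a)]
\item $k$-morphisms with $\varphi^*L(T)\subset L(T')$, such as faces and degeneracies;
\item morphisms whose coordinates differ from those of a morphism of type (a) by elements of $R(T')$.
\end{enumerate}
For (b), expand a product $\prod_j(\varphi^*\ell_j+\rho_j)$ with $\rho_j\in R(T')$, and note that every subproduct of $\ell_1\cdots\ell_r$ lies in $L(T)$.

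\subsection{Realizations}

We write $|E_\bullet|$ for the colimit of a simplicial or cubical spectrum. The $n$-th layer of its skeletal filtration is the $n$-fold suspension of a summand of $E_n$, with homotopy groups $\pi_*E_n/(\text{degenerate elements})$. In particular, the realization of a cubical abelian group is its non-degenerate complex.

Let $E$ be a Zariski sheaf of spectra on the category $\Sm$ of smooth $k$-schemes, and put $E_W(Y)=\fib(E(Y)\to E(Y\setminus W))$.

\begin{definition}
With $W$ running through the closed subsets with modulus $D$, set
\begin{gather*}
E(X|D;T)=\colim_W E_W(X^\circ\times T),\\
E(X|D)=|E(X|D;\square^\bullet)|,\qquad E^\Delta(X|D)=|E(X|D;\Delta^\bullet)|.
\end{gather*}
\end{definition}

These constructions are exact in $E$. They are also functorial on affine modulus pairs. To see this, extend $E$ to all $k$-schemes of finite type by left Kan extension and Zariski sheafification. For $g\in1+J(T)$, the zero locus $V(g)\subset X\times T$ misses $D\times T$, so $E(X|D;T)=\colim_gE_{V(g)}(X\times T)$; and $1+J(T)$ is functorial. If $E$ is homotopy invariant, forgetting supports gives a map $E(X|D)\to E(X^\circ)$.

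We regard all our objects as presheaves on affine \'etale $X$-schemes. A tower $\{G_m\}_{m\ge1}$ of abelian presheaves is \emph{negligible} if there is $c$ such that $G_{cm}\to G_m$ is zero for all $m$. Such towers form a Serre subcategory. A map of towers of presheaves of spectra is a \emph{pro equivalence} if each homotopy presheaf of its cofiber is negligible. By the skeletal spectral sequence, a degreewise pro equivalence between uniformly bounded below simplicial or cubical objects realizes to a pro equivalence.

\begin{lemma}\label{lem:homotopy}
Suppose that all the spectra $E(X|D;T)$ are connective. Then:
\begin{enumerate}[label=\upshape(\roman*)]
\item $E(X|D)\to|E(X|D;\square^\bullet\times\Delta^\bullet)|$ is an equivalence.
\item The resulting natural map $\gamma\colon E^\Delta(X|mD)\to E(X|mD)$ is a pro equivalence.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Let $v_0$ be a vertex of $\Delta^p$. The contraction
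\begin{equation}\label{eq:contraction}
\square^1\times\Delta^p\to\Delta^p,\qquad(t,u)\mapsto(1-t)v_0+tu
\end{equation}
times $\square^n$ is admissible of type (a). Pull-back along it, with signs, is a chain homotopy on $\pi_qE(X|D;\square^\bullet\times\Delta^p)$ between the identity and the retraction onto $\pi_qE(X|D;\square^\bullet)$ given by $v_0$. Thus $E(X|D)\to|E(X|D;\square^\bullet\times\Delta^p)|$ is an equivalence for every $p$. (Compare the cube invariance of \cite{Mi}.)

(ii) Let $s_j\colon\Delta^{p+1}\to\Delta^p$ be the degeneracies and $\lambda_j=u_{j+1}+\dots+u_{p+1}$. For fixed $n$, the maps
\[
\square^n\times\Delta^{p+1}\to\square^n\times\Delta^p,\qquad(t,u)\mapsto(\lambda_j(u)t,s_j(u))
\]
form a prism homotopy between the identity and $t\mapsto0$. They pull $L$ back into the span of products of $n+1$ elements of $L$, hence $J_{(n+1)m}$ into $J_m$. So the cokernel of the split injection $\pi_qE(X|mD;\Delta^\bullet)\to\pi_qE(X|mD;\square^n\times\Delta^\bullet)$ has negligible homology. Now realize, first simplicially and then in $n$.
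\end{proof}

\subsection{The slice filtration}

Let $\Fil^iK$ $(i\ge0)$ be the slice filtration of $K=\Fil^0K$ on $\Sm$, and $\M^i=\Fil^iK/\Fil^{i+1}K=\Z(i)[2i]$. These are homotopy invariant Nisnevich sheaves. We use the following facts from \cite{Bl94} and \cite[\S\S3--9]{Le08}; see also \cite{FS}. Over an imperfect field they follow by continuity from the prime field. Let $Y$ be smooth and equidimensional, and $W\subset Y$ closed.
\begin{enumerate}[(M1)]
\item $\Fil^iK(Y)$ is $(i-\dim Y)$-connective.
\item $\pi_q\M^i_W(Y)=\CH_{\dim Y-i}(W,q)$. Thus $\M^i_W(Y)$ is connective. If $W$ has codimension $\ge i$, it is the discrete group of codimension $i$ cycles supported on $W$, compatibly with pull-back of cycles.
\item Let $z^i_W(Y,\bullet)$ be Bloch's simplicial complex of cycles supported on $W\times\Delta^\bullet$. The map $z^i_W(Y,\bullet)\to|\M^i_{W\times\Delta^\bullet}(Y\times\Delta^\bullet)|\simeq\M^i_W(Y)$ given by (M2) is an equivalence.
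\end{enumerate}
Lemma \ref{lem:homotopy} applies to $\M^i$ by (M2). It applies to $K$ because $K_W(Y)=G(W)$.

\section{Comparison with the cycle complex}\label{sec:cycles}

By Lemma \ref{lem:val} and (M2), the group $z^i(X|D,n)$, before dividing by degenerate cycles, is the colimit of the $\M^i_W(X^\circ\times\square^n)$ over those $W$ with modulus $D$ which meet all faces in codimension $\ge i$. Enlarging the supports gives a cycle class map, natural for \'etale morphisms. This section proves that it is an equivalence, for each fixed modulus.

\begin{theorem}\label{thm:cycles}
For every affine modulus pair, $z^i(X|D,\bullet)\to\M^i(X|D)$ is an equivalence.
\end{theorem}

\subsection{Two auxiliary complexes}\label{ss:aux}

Put $Y=Y_n=X^\circ\times\square^n$, and let $U\subset Y$ be open. Below, $F$ and $G$ denote faces of $\square^n$ and $\Delta^p$ respectively. We define two simplicial abelian groups.
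\begin{itemize}
\item $C(U)_p$ is the group of codimension $i$ cycles on $U\times\Delta^p$ whose support has modulus $D$, for the box $\square^n\times\Delta^p$, and meets every $X^\circ\times F\times G$ properly.
\item $C(Y;U)_p$ is the group of codimension $i$ cycles on $Y\times\Delta^p$ with modulus $D$ which meet every $Y\times G$ properly and restrict to elements of $C(U)_p$.
\end{itemize}
The following moving lemma is proved in Appendix \ref{app:moving}.

\begin{lemma}\label{lem:moving}
Let $g\in1+J(\square^n)$ and $U=U_g:=Y\setminus V(g)$.
\begin{enumerate}[label=\upshape(\roman*)]
\item The inclusion $C(Y)\subset C(Y;U)$ is a quasi-isomorphism.
\item The restriction $C(Y;U)\to C(U)$ has acyclic cokernel.
\end{enumerate}
\end{lemma}

Since $1+J(\square^n)\subset1+J(\square^n\times\Delta^p)$, the set $V(g)\times\Delta^p$ has modulus $D$. So the kernel in (ii) is all of $z^i_{V(g)}(Y,\bullet)$, and we obtain equivalences
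\begin{equation}\label{eq:fibers}
\fib(C(Y)\to C(U))\xrightarrow{\simeq}\fib(C(Y;U)\to C(U))\xleftarrow{\simeq}z^i_{V(g)}(Y,\bullet).
\end{equation}
The advantage of the left hand side is that it can be restricted to the faces of $\square^n$.

\subsection{Proof of Theorem \ref{thm:cycles}}

Set $P_n=\colim_g\fib(C(Y_n)\to C(U_g))$. This is a cubical object in complexes. Every cycle in $C(U_g)_0$ vanishes on some smaller $U_{gg'}$, so $\colim_gC(U_g)_0=0$. Hence the inclusion of zero-simplices $C(Y_n)_0\to C(Y_n)$ lifts naturally to $P_n$. We get maps
\[
z^i(X|D,\bullet)=|C(Y_\bullet)_0|\xrightarrow{a}|P_\bullet|\xrightarrow{b}|C(Y_\bullet)_\bullet|\xrightarrow{c}|\M^i(X|D;\square^\bullet\times\Delta^\bullet)|,
\]
where $c$ is the cycle class map. The composite $cba$ is the map of the theorem followed by the equivalence of Lemma \ref{lem:homotopy}(i). It suffices to show that $ba$ and $cb$ are equivalences, for then so are $b$, $a$ and $c$.

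For $ba$ we repeat the proof of Lemma \ref{lem:homotopy}(i). We only need to check that pull-back along \eqref{eq:contraction} preserves proper intersection with faces. Over $t=1$ the map is the identity, and over $t=0$ it is the projection onto the face $v_0$. Over $t\ne0$ it induces a smooth map from $\mathbb G_m\times G$ to the face spanned by $G$ and $v_0$. In each case the inverse image of a cycle in $C(Y_n)_p$ has codimension $\ge i$, as required.

For $cb$, consider the square of cycle class maps
\[
\begin{array}{ccc}
C(Y)_p&\longrightarrow&\colim_W\M^i_W(Y\times\Delta^p)\\
\downarrow&&\downarrow\\
C(U_g)_p&\longrightarrow&\colim_W\M^i_W(U_g\times\Delta^p),
\end{array}
\]
where $W$ runs through the closed subsets of $Y\times\Delta^p$ with modulus $D$. It is natural in $n$, $p$ and $g$. The fiber of the right vertical map is $\M^i_{V(g)\times\Delta^p}(Y\times\Delta^p)$, because $V(g)\times\Delta^p$ is one of the $W$. Passing to fibers gives a map of cubical spectra
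\[
P_n\longrightarrow\colim_g|\M^i_{V(g)\times\Delta^\bullet}(Y_n\times\Delta^\bullet)|\simeq\M^i(X|D;\square^n).
\]
The top arrow of the square extends to $C(Y;U_g)_p$. So this map is an equivalence for each $n$, by \eqref{eq:fibers} and (M3). By construction, $cb$ is its realization followed by the equivalence of Lemma \ref{lem:homotopy}(i). \qed

\section{Comparison with relative $K$-theory}\label{sec:K}

We now identify the theory attached to $K$. Write $K^c=\tau_{\ge0}K$.

\begin{theorem}\label{thm:K}
There is a map $\theta\colon\tau_{\ge0}K(X,D)\to K^\Delta(X|D)$, natural in the affine modulus pair $(X,D)$, such that $\tau_{\ge0}K(X,mD)\to K^\Delta(X|mD)$ is a pro equivalence.
\end{theorem}

\subsection{A resolution of the modulus}

Put $R^p=R(\Delta^p)$, $J^p=J(\Delta^p)$ and $B^p=(1+J^p)^{-1}R^p$. If $I=(f)$, then
\[
R^p=A[s_1,\dots,s_p],\qquad s_j=f\cdot(u_0+\dots+u_{j-1}),
\]
and $J^p=(f,s_1,\dots,s_p)$. In general, therefore, $X^\circ\times\Delta^p$ is the open part of $\Spec R^p$ over $X^\circ$, and $B^p/J^pB^p=R^p/J^p=A/I$.

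The next argument is a variant of the proof that connective $K$-theory is left Kan extended from smooth algebras \cite[Appendix A]{EHKSY}.

\begin{lemma}\label{lem:resolution}
The map $|K^c(B^\bullet)|\to K^c(A/I)$ is bijective on $\pi_q$ for $q\ge1$ and injective on $\pi_0$.
\end{lemma}
\begin{proof}
If $I=(f)$, then $R^\bullet$ is the bar construction for $A\otimes^L_{A[s]}A\simeq A/f$, where $s$ acts by $0$ and by $f$. Thus $J^\bullet$ is acyclic. This is a local statement, so it holds for all $I$.

It follows that $J^\bullet B^\bullet$ is acyclic. Indeed, let $x=a/b$ with $a\in J^p$ and $b\in1+J^p$ have all faces zero. Each $d_ja$ is killed by an element of $1+J^{p-1}$. Multiplying $a$ and $b$ by degeneracies of these elements, we may assume that all $d_ja$ vanish. Choose $a'\in J^{p+1}$ with $d_0a'=a$ and other faces zero. Then $a'/s_0b$ has boundary $x$.

The ideal $J^pB^p$ lies in the Jacobson radical. So $\GL_r(B^\bullet)\to\GL_r(A/I)$ is degreewise surjective, with contractible kernel $1+M_r(J^\bullet B^\bullet)$. Therefore $|B\GL(B^\bullet)^+|\to B\GL(A/I)^+$ is a homology equivalence of connected infinite loop spaces, and $|\tau_{\ge1}K(B^\bullet)|\simeq\tau_{\ge1}K(A/I)$. Finally $K_0(B^\bullet)$ is a simplicial subgroup of the constant group $K_0(A/I)$, so it is constant.
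\end{proof}

\begin{lemma}\label{lem:prohtpy}
For each $p$, the map $K(A)\to K(R^p_m)$ is a pro equivalence.
\end{lemma}
\begin{proof}
By Mayer-Vietoris for a fixed finite affine cover of $X$, we may assume $I=(f)$. The transition map $R^p_{m+N}\to R^p_m$ is then the endomorphism $s_j\mapsto f^Ns_j$ of $A[s_1,\dots,s_p]$. Apply Theorem \ref{thm:NK} to one variable at a time. For $N$ large, independently of $m$ and of the \'etale $A$-algebra, this endomorphism has the same effect on $K$-groups as $s_j\mapsto0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:K}}

Consider
\[
G^p_m=\fib(K(R^p_m)\to K(B^p_m))=\colim_{g\in1+J^p_m}K_{V(g)}(\Spec R^p_m).
\]
Restriction to $X^\circ\times\Delta^p$ gives $G^p_m\to K(X|mD;\Delta^p)$. We claim that this is a pro equivalence. We have $J^p_{2m}\subset I^mR^p_m$. So for $g\in1+J^p_{2m}$, the zero locus of $g$ in $\Spec R^p_m$ lies inside $X^\circ\times\Delta^p$. Excision \cite{TT} now gives a map $K(X|2mD;\Delta^p)\to G^p_m$, and its two composites with restriction are the transition maps. This proves the claim.

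In particular the negative homotopy groups of $G^p_m$ are negligible. The map $\fib(K^c(R^p_m)\to K^c(B^p_m))\to G^p_m$ is bijective on $\pi_q$ for $q\ge0$ and injective on $\pi_{-1}$, and its source is $(-1)$-connective. So it is a pro equivalence as well. Realizing, and using Lemma \ref{lem:prohtpy}, we obtain pro equivalences
\[
H_m:=\fib(K^c(A)\to|K^c(B^\bullet_m)|)\to\fib(|K^c(R^\bullet_m)|\to|K^c(B^\bullet_m)|)\to K^\Delta(X|mD).
\]
The last term is connective, so $\tau_{\ge0}H_m\to K^\Delta(X|mD)$ is still a pro equivalence. By Lemma \ref{lem:resolution}, the natural map $\tau_{\ge0}H_m\to\tau_{\ge0}K(A,I^m)$ is an equivalence. We define $\theta$ by inverting it. \qed

\medskip
By construction, $\theta$ is $K^c(A)$-linear and commutes with the maps to $K(X^\circ)$.

\section{Chern character and applications}\label{sec:applications}

\subsection{The spectral sequence}

Now let $(X,D)$ be any modulus pair of dimension $d$. For $E$ as in \S\ref{sec:theories}, let $E^\tau(X|D)$ be the $\tau$-hypercohomology on $X$ of the presheaf $E(-|D)$, defined on affine objects. This is functorial in $(X,D)$. Theorem \ref{thm:cycles} gives
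\[
\pi_n(\M^i)^\tau(X|D)=\CH^i_\tau(X|D,n).
\]
In particular these groups are contravariant on $\MSm$ (on affine pairs, if $\tau$ is trivial). For the Nisnevich topology, contravariance is due to Kai \cite{Kai}.

\begin{theorem}\label{thm:ss}
Parts {\upshape(i)} and {\upshape(ii)} of Theorem \ref{main} hold. More precisely, for each $n\ge0$ there is $c$ such that the transition from $cm$ to $m$ kills the kernel and the cokernel of $K_n(X,mD)\to K^\tau_n(X|mD)$.
\end{theorem}
\begin{proof}
The spectra $(\Fil^iK)^\tau(X|D)$ filter $K^\tau(X|D)$, with layers $(\M^i)^\tau(X|D)$. For affine $X$, (M1) shows that $\Fil^iK(X|D;\square^r)$ is $(i-d-r-1)$-connective. So $\Fil^iK(X|D)$ is $(i-d-1)$-connective. The $\tau$-cohomological dimension is at most $d$, whence in general
\begin{equation}\label{eq:conn}
(\Fil^iK)^\tau(X|D)\text{ is }(i-2d-1)\text{-connective}.
\end{equation}
This proves (i).

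By Theorem \ref{thm:K} and Lemma \ref{lem:homotopy}(ii), the map $\gamma\theta\colon\tau_{\ge0}K(-,mD)\to K(-|mD)$ is a pro equivalence of presheaves. The descent spectral sequence has at most $d+1$ columns, so the same holds on hypercohomology. Relative $K$-theory satisfies $\tau$-descent \cite{TT}, and its negative homotopy sheaves contribute only to negative degrees. Hence the hypercohomology of $\tau_{\ge0}K(-,mD)$ has $\pi_n=K_n(X,mD)$ for $n\ge0$.
\end{proof}

\begin{remark}\label{rem:sharp}
The pro system cannot be dropped. Take $X=\Spec\Q[x,y,(1+xy)^{-1}]$ and $D=\{xy=0\}$. The unit $1+xy$ gives a class in $K_1(X,D)$, and $K^\tau(X|D)$ is a module over $K(X^\circ)$. So the symbol $\{1+xy,x\}\in K_2(X^\circ)$, of the kind studied in \cite{RS}, comes from $K_2^\tau(X|D)$. Its $d\log$ is $dy\wedge dx/(1+xy)$, which is non-zero in $\Omega^2_D=\Omega^2_X/(x,y)$. Hence no non-zero multiple of this symbol comes from $K_2(X,D)$.

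For the trivial topology the range $n\ge0$ is also sharp: $K_{-1}(\mathbb A^1,m\{0,1\})=\Z$ for all $m$, while $K(X|D)$ is connective.
\end{remark}

\subsection{Chern character and Chern classes}

We first bound the denominators of the Chern character on $\Sm$.

\begin{lemma}\label{lem:kappa}
For each $i\ge0$ there are an integer $a_i>0$, depending only on $i$, and a map $\kappa_i\colon K/\Fil^{i+1}K\to\M^i$ which restricts to multiplication by $a_i$ on $\M^i$. Rationally, $\kappa_i/a_i$ is the $i$-th component of the Chern character.
\end{lemma}
\begin{proof}
Work in the stable motivic homotopy category. Let $f_j$ and $s_j$ be the effective covers and the slices of $\mathrm{KGL}$. Then $\Hom(f_j,s_j)=\Z$ and $\Hom(f_j,s_j[-1])=0$, and likewise after inverting integers.

For $l=2,3$, the Adams operation $\psi^l$ on $\mathrm{KGL}[1/l]$ \cite[\S5.3]{Ri} acts on $s_j[1/l]$ by $l^j$. So $\psi^l-l^j$ lifts uniquely to a map $f_j[1/l]\to f_{j+1}[1/l]$. Compose these lifts for $j<i$ to get $\vartheta_l\colon f_0[1/l]\to f_i[1/l]$, and let $\kappa^{l}$ be its projection to $s_i[1/l]$. Put $Q_l(x)=\prod_{j<i}(x-l^j)$ and $b_l=Q_l(l^i)$. On $f_i$, the map $\kappa^l$ is $b_l$ times the projection.

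After inverting $6$, uniqueness of the lifts shows that $\vartheta_2$ commutes with $\psi^3$. Also $Q_3(\psi^3)$ is $\vartheta_3$ followed by $f_i\to f_0$. Therefore
\[
b_3\kappa^2=\kappa^2\circ Q_3(\psi^3)=b_2\kappa^3 .
\]
So $b_3\kappa^2$ and $b_2\kappa^3$ glue to a map $\kappa_i\colon f_0\to s_i$. It factors through $f_0/f_{i+1}$ by orthogonality of slices, and we take $a_i=b_2b_3$. Rationally, $\kappa^2/b_2$ is the projection onto the weight $i$ eigenspace, which is the $i$-th Chern character.
\end{proof}

Let $\ch_n$ be the composite of $K_n(X,D)\to K_n^\tau(X|D)$ with $(\kappa_i/a_i)_i$. It is defined up to isogeny, since only finitely many $i$ contribute by \eqref{eq:conn}.

\begin{theorem}\label{thm:ch}
For $n\ge0$, the map $\ch_n\colon\{K_n(X,mD)\}_{m,\Q}\to\{\CH^*_\tau(X|mD,n)\}_{m,\Q}$ is an isomorphism in $\proAb$.
\end{theorem}
\begin{proof}
Take $N=n+2d+2$. The cofiber of $(\kappa_0,\dots,\kappa_N)\colon K/\Fil^{N+1}K\to\bigoplus_{i\le N}\M^i$ is an iterated extension of the $\M^i/a_i$. By \eqref{eq:conn}, the kernel and cokernel of
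\[
(\kappa_i)_i\colon K^\tau_n(X|mD)\to\CH^*_\tau(X|mD,n)
\]
are therefore killed by $\prod_{i\le N}a_i^2$, which does not depend on $m$. Conclude by Theorem \ref{thm:ss}.
\end{proof}

\begin{theorem}\label{thm:classes}
For $n\ge0$ and $i\ge1$ there are maps $\mathsf C_{n,i}\colon K_n(X,D)\to\CH^i_\tau(X|D,n)$, natural in $(X,D)$, which are the usual Chern classes when $D=\emptyset$. They are additive for $n>0$ and satisfy the Whitney sum formula for $n=0$. Their Chern character is $\ch_n$.
\end{theorem}

Here two classes with modulus are multiplied by letting one of them act through its image in $\CH^*(X^\circ,*)$.

\begin{proof}
The usual Chern classes \cite{Gi} are pointed maps $\Omega^\infty K\to\Omega^\infty\M^i$ of presheaves of spaces on $\Sm$. They induce maps on the spaces with supports. The functor $\Omega^\infty$ commutes with simplicial realizations of connective spectra. So for affine $X$ we get
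\[
\Omega^\infty K(X,D)\xrightarrow{\theta}\Omega^\infty K^\Delta(X|D)\longrightarrow\Omega^\infty(\M^i)^\Delta(X|D)\xrightarrow{\gamma}\Omega^\infty\M^i(X|D).
\]
Sheafify and take $\pi_n$.

The Whitney formula, and the expression of the Chern character through Chern classes, hold up to pointed homotopy on $\Sm$. They therefore pass to supports and to realizations. The product of two classes with supports can be computed after forgetting the support of one of them, and $\gamma$ is linear over $\M^*(X^\circ)$. This identifies the products with those described above.
\end{proof}

\subsection{Henselian dvr and additive higher Chow groups}

Let $k$ have characteristic zero. For affine $X$ and the trivial topology, the constants in Theorems \ref{thm:ss} and \ref{thm:ch} are uniform over affine \'etale $X$-schemes. So these theorems persist under localization and henselization.

\begin{theorem}\label{thm:dvr}
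Let $X=\Spec A$ be the henselization of a smooth curve at a closed point $D$. Then $\{\CH^*(X|mD,n)\}_{m,\Q}\to\CH^*(X,n)_\Q$ is a monomorphism in $\proAb$. Moreover, the Chern character of \cite{IK} equals $\ch_n$ in this case, and so is an isomorphism.
\end{theorem}
\begin{proof}
Let $F$ be the fraction field of $A$. By \cite[Lemma 4.4]{IK}, $K_{n+1}(A)\to\{K_{n+1}(mD)\}_m$ is a pro epimorphism. So $\{K_n(X,mD)\}_m\to K_n(A)$ is a pro monomorphism. Also $K_n(A)\to K_n(F)$ is injective \cite{Qu}. By Theorem \ref{thm:ch} for $(X,D)$ and for $(\Spec F,\emptyset)$, the map $\{\CH^*(X|mD,n)\}_{m,\Q}\to\CH^*(F,n)_\Q$ is a monomorphism. It factors through $\CH^*(X,n)_\Q$, and the two Chern characters agree after composing with it.
\end{proof}

Recall that $\TCH^p(R,n;m)=\CH^p(\mathbb A^1_R|(m+1)\{0\},n-1)$.

\begin{theorem}\label{thm:additive}
Let $R$ be a regular semi-local ring essentially of finite type over $k$. Then $\{\TCH^p(R,n;m)\}_m=0$ for $n\ge1$ and $p\ne n$.
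\end{theorem}
\begin{proof}
Put $X=\Spec R[x]$, $D=\{x=0\}$ and $R_m=R[x]/x^m$. Then $K_{n-1}(X,mD)\simeq K_n(R_m,(x))$, compatibly with the action of $K_*(R)$. By \cite[Corollary 1.4]{GK}, this pro group is the relative Milnor $K$-group. The latter is $xR_m\otimes_R\Omega_R^{n-1}$ and is generated by the symbols $\{\exp(a),u_2,\dots,u_n\}$ with $a\in xR_m$ and $u_j\in R^\times$; see \cite{GK} and the proof of \cite[Lemma 4.4]{IK}. Thus $\{K_{n-1}(X,mD)\}_m$ is pro generated by products of $K_0(X,mD)$ with $n-1$ units of $R$.

For $n=1$ the theorem is known: the case $p=0$ is trivial, and the case $p>n$ is due to Krishna and Park (see the remarks after \cite[Question 1.6]{GK}). So $\ch_0$ is concentrated in codimension one. The Chern character is rationally multiplicative, and sends a unit of $R$ to $\CH^1(R,1)_\Q$. Hence $\ch_{n-1}\otimes\Q$ is concentrated in codimension $n$. It is a pro epimorphism by Theorem \ref{thm:ch}, so $\{\TCH^p(R,n;m)\otimes\Q\}_m=0$ for $p\ne n$. Finally, the groups $\TCH^p(R,n;m)$ are modules over the big Witt ring of $k$ \cite{KPa}, so they are $\Q$-vector spaces.
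\end{proof}

\appendix

\section{A lemma on $NK$-groups}\label{app:NK}

This appendix supplies the uniform bound used in Lemma \ref{lem:prohtpy}; compare \cite[Proposition 5.14]{KST}. Recall that $NK_q(A)=\ker(K_q(A[s])\to K_q(A))$.

\begin{theorem}\label{thm:NK}
Let $A$ be a $k$-algebra of finite type and $f\in A$ with $A[1/f]$ smooth. There is $N$ such that $s\mapsto f^Ns$ induces the zero map on $NK_q(A')$, for every $q\in\Z$ and every $A'$ which is \'etale over a polynomial ring over $A$.
\end{theorem}

\subsection{Factoring a power of $f$}

Write $A^e=A\otimes_kA$. Truncate a resolution of $A$ by finite free $A^e$-modules at a length $l\ge\dim A$. This gives a perfect complex $P$ and a map $\varepsilon\colon P\to A$ with cofiber $\Omega[l+1]$, for a finite module $\Omega$. The $A$-module $\mathrm{Ext}^{l+1}_{A^e}(A,\Omega)$ vanishes after inverting $f$, by smoothness. So some $a=f^N$ kills the class of $A\to\Omega[l+1]$, and there is $\eta\colon A\to P$ with $\varepsilon\eta=a$.

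Such a factorization, with the same $N$, exists for every $A'$ in the theorem. For a polynomial extension, tensor with the perfect bimodule $k[x_1,\dots,x_r]$. For an \'etale extension, use that $A'$ is a summand of $A\otimes_{A^e}A'^e$. From now on we write $A$ for $A'$.

We may also assume that $P$ is supported on the diagonal. Indeed, $\eta$ factors through the local cohomology of $P$ along the diagonal. This is a filtered colimit of uniformly bounded complexes $\mathrm{Kos}^\vee\otimes P$, where $\mathrm{Kos}$ is the Koszul complex on powers of generators of the diagonal ideal. As $A$ is pseudo-coherent over $A^e$, the map $\eta$ factors through one of them, and we replace $P$ by that complex.

Let $D^b(A)$ denote the $\infty$-category of bounded coherent complexes. For $V\in D^b(A)$, put
\[
\Psi V=P\otimes^L_AV=P\otimes^L_{A^e}(A\otimes_kV).
\]
Its cohomology is bounded, coherent over $A^e$ and supported on the diagonal, hence coherent over $A$. It lies in the thick subcategory generated by $A\otimes_kV$, so it has finite Tor dimension over the left copy of $A$. Thus we have an exact functor $\Psi\colon D^b(A)\to\Perf(A)$, with natural maps $\eta\colon V\to\Psi V$ and $\varepsilon\colon\Psi V\to V$ whose composite is $a$.

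\subsection{Proof of Theorem \ref{thm:NK}}

The group $NK_{q-1}(A)$ is a natural summand of $NK_q(A[x^{\pm1}])$, so we may assume $q\ge1$. For $\mathcal C=\Perf(A)$ or $D^b(A)$, let $\Nil(\mathcal C)$ be the category of pairs $(V,\nu)$ with $V\in\mathcal C$ and $\nu$ an endomorphism which is nilpotent on cohomology. These are the perfect, respectively bounded coherent, complexes over $A[x]$ supported on $x=0$. We use two standard facts.
\begin{enumerate}[(1)]
\item $V\mapsto(V,0)$ induces an equivalence $K(D^b(A))\simeq K(\Nil(D^b(A)))$, by d\'evissage \cite{Qu}.
\item The cokernel of $K_{q-1}(A)\to K_{q-1}(\Nil(\Perf(A)))$, $V\mapsto(V,0)$, is $NK_q(A)$. Under this identification, $(V,\nu)\mapsto(V,a\nu)$ corresponds to $s\mapsto as$; see \cite[V.8]{We13} and \cite{We81}.
\end{enumerate}

Define an exact functor
\[
\Theta\colon\Nil(D^b(A))\to\Nil(\Perf(A)),\qquad(V,\nu)\mapsto(\Psi V,\eta\nu\varepsilon).
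\]
It is well defined because $(\eta\nu\varepsilon)^{r+1}=a^r\eta\nu^{r+1}\varepsilon$. It sends $(V,0)$ to $(\Psi V,0)$. By (1), the map which $\Theta$ induces into the cokernel in (2) is therefore zero.

Now let $V$ be perfect, and put $\beta=\nu\varepsilon$. Then $\eta$ is a natural morphism
\[
(V,a\nu)=(V,\beta\eta)\longrightarrow(\Psi V,\eta\beta)=\Theta(V,\nu).
\]
The endomorphism $(\beta\eta,\eta\beta)$ of the arrow $\eta$ factors naturally through the identity arrow of $\Psi V$, as $(\eta,\id)$ followed by $(\beta,\eta\beta)$. So it induces a naturally null endomorphism of $\mathrm{cofib}(\eta)$. By additivity, $(V,\nu)\mapsto(V,a\nu)$ and $\Theta$ induce the same map on the cokernel in (2). That map is zero. \qed

\section{Moving algebraic cycles}\label{app:moving}

We prove Lemma \ref{lem:moving}, keeping the notation of \S\ref{ss:aux}. Both parts assert that a certain complex is acyclic. By Lemma \ref{lem:val}, these complexes admit pull-backs and push-forwards along finite extensions of $k$. The usual norm argument with infinite pro-$l$ extensions therefore lets us assume that $k$ is infinite.

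We use the following fact twice. Let $S$ be equidimensional, $\mathbb V$ an affine space, $\varphi\colon S\times\mathbb V\to S'$ a smooth map, and $W\subset S'$ closed of codimension $\ge i$. Then $\varphi(-,v)^{-1}W$ has codimension $\ge i$ in $S$ for general $v\in\mathbb V(k)$.

\subsection{Translation}

Part (i) is proved by Bloch's generic translation \cite{Bl86}, scaled by the modulus as in \cite{Kai}. Let $\Lambda\subset I$ be a finite-dimensional $k$-subspace generating $I$. For $v\in\Lambda^n$, consider
\[
H_j\colon Y\times\Delta^{p+1}\to Y\times\Delta^p,\qquad(x,t,u)\mapsto(x,\ t+\lambda_j(u)v(x),\ s_j(u)),
\]
with $\lambda_j$ and $s_j$ as in Lemma \ref{lem:homotopy}. These maps are admissible of type (b). They form a prism homotopy $H$ between the identity and the translation $T_v$ by $v$.

Let $V\in C(Y;U)_p$. On the part of $X^\circ\times F\times G$ where $\lambda_j\ne0$, the family of maps $H_j$, with $v$ varying, is smooth over $Y\times s_j(G)$. This is because $\Lambda$ has no common zero on $X^\circ$. So $H_j^{-1}|V|$ has codimension $\ge i$ there, for general $v$. Where $\lambda_j=0$, the map $H_j$ agrees with the degeneracy $s_j$, which preserves all the proper intersection conditions.

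Hence, for general $v$, we have $HV\in C(Y;U)$ and $T_v^*V\in C(Y)$. Likewise $H\partial V\in C(Y)$ if $\partial V\in C(Y)$. The homotopy formula now shows that $C(Y;U)/C(Y)$ is acyclic. \qed

\subsection{Levine's subdivision}

Call a closed subset of $U\times\Delta^r$ \emph{extendable} if its closure meets every $Y\times G$ in codimension $\ge i$. Let $S_r(\Delta^N)$ be the free abelian group on the $k$-morphisms $\Delta^r\to\Delta^N$, with the usual boundary, and let $\delta_j$ be the face maps. We need the part of Levine's theorem which concerns $\Delta^N$ and its faces of codimension one.

\begin{theorem}{\upshape (\cite[Theorem 1.9]{Le01}; see also the proof of \cite[Theorem 3.2.1]{Le08})}\label{thm:levine}
Let $W\subset U\times\Delta^N$ be closed and meet all $U\times G$ in codimension $\ge i$. Let $W_j\subset\delta_j^{-1}W$ be extendable closed subsets, $0\le j\le N$. Then there are chains $h\in S_{N+1}(\Delta^N)$, $\psi\in S_N(\Delta^N)$ and $h_j\in S_N(\Delta^{N-1})$ with
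\begin{equation}\label{eq:levine}
\partial h=\id-\psi-\sum_j\delta_j\circ h_j,
\end{equation}
such that $\sigma^{-1}W$ is extendable for every $\sigma$ occurring in $\psi$, and $\sigma^{-1}W_j$ is extendable for every $\sigma$ occurring in $h_j$.
\end{theorem}

These simplices have uncontrolled degree, so they destroy the modulus condition. We shall make them nearly linear along $D$ while changing them very little along $V(g)$. The next lemma shows that such a change is harmless over $V(g)$.

\begin{lemma}\label{lem:perturb}
Let $W\subset U\times\Delta^r$ be closed and $\sigma\colon\Delta^N\to\Delta^r$ a $k$-morphism. There is $c$ with the following property. If a $Y$-morphism $\tilde\sigma\colon Y\times\Delta^N\to Y\times\Delta^r$ is congruent to $\sigma$ modulo $g^{c+1}$, then
\[
\overline{\tilde\sigma^{-1}W}\cap V(g)\subset\overline{\sigma^{-1}W}.
\]
\end{lemma}
\begin{proof}
The scheme $Y$ is affine. Let $\mathfrak a$ and $\tilde{\mathfrak a}$ be the pull-backs of the ideal of $\overline W$ along $\sigma$ and $\tilde\sigma$. Their $g$-saturations $\mathfrak b$ and $\tilde{\mathfrak b}$ define the two closures. Choose $c$ with $g^c\mathfrak b\subset\mathfrak a$. Since $\mathfrak a\subset\tilde{\mathfrak a}+(g^{c+1})$, for each $b\in\mathfrak b$ there is $b'$ with $g^c(b-gb')\in\tilde{\mathfrak a}$. Hence $\mathfrak b\subset\tilde{\mathfrak b}+(g)$.
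\end{proof}

\subsection{Proof of Lemma \ref{lem:moving}(ii)}

The image of $C(Y;U)\to C(U)$ consists of the cycles with extendable support. The cokernel is a simplicial abelian group, and is zero in degree $0$. So any homology class of it is represented by some $V\in C(U)_N$, $N\ge1$, all of whose faces $\delta_j^*V$ have extendable support. Apply Theorem \ref{thm:levine} to $W=|V|$ and $W_j=|\delta_j^*V|$.

Let $\Sigma$ be the finite set consisting of $\id$, the simplices occurring in $h$, $\psi$ and the $\delta_j\circ h_j$, and all their iterated faces. For $\sigma\colon\Delta^r\to\Delta^N$ in $\Sigma$, let $G_\sigma$ be the smallest face containing its image. Let $\sigma^{\mathrm{lin}}$ be the affine linear map which agrees with $\sigma$ on the vertices.

Fix an integer $\mu$ larger than $N+2$, than the degrees of all $\sigma\in\Sigma$, and than the constants of Lemma \ref{lem:perturb} for the pairs $(W,\sigma)$ and $(W_j,\sigma)$ in Theorem \ref{thm:levine}. Write $g=1-y$ with $y\in J(\square^n)$, and put $e=1-(1-y^\mu)^\mu$. Then
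\[
e\in J(\square^n)^\mu,\qquad e\equiv1\bmod g^\mu .
\]
Let $\Lambda\subset I^\mu$ be a finite-dimensional subspace generating $I^\mu$. For $\sigma\in\Sigma$ choose $v_\sigma\in\Lambda\otimes_k\vec G_\sigma$, where $\vec G_\sigma$ is the space of translations of $G_\sigma$. We take $v_\sigma=0$ if $\sigma$ is $\id$ or one of its faces, and take the remaining $v_\sigma$ general. Define $Y$-morphisms $\tilde\sigma\colon Y\times\Delta^r\to Y\times\Delta^N$ by
\[
\tilde\sigma(u)=\sigma^{\mathrm{lin}}(u)+e\cdot\bigl(\sigma(u)-\sigma^{\mathrm{lin}}(u)\bigr)+g^\mu\sum_{\emptyset\ne B\subset\{0,\dots,r\}}\Bigl(\prod_{b\in B}u_b\Bigr)v_{\sigma|B},
\]
where $\sigma|B$ is the face of $\sigma$ with vertex set $B$. The last term is a general position device in the style of Suslin \cite{Su}. We check four properties.

\smallskip
(1) \emph{Faces.} The map $\tilde\sigma$ lands in $Y\times G_\sigma$, and its formation commutes with taking faces. Moreover $\widetilde{\id}=\id$. So \eqref{eq:levine} remains true for the new maps.

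\smallskip
(2) \emph{Modulus.} We have $J(\square^n)\cdot L(\Delta^r)\subset J(\square^n\times\Delta^r)$. Hence a polynomial in $u$ of degree $\le\mu$, multiplied by $e$ or by an element of $\Lambda$, lies in $R(\square^n\times\Delta^r)$. This ring also contains $g$. Thus $\tilde\sigma$ is admissible of type (b).

\smallskip
(3) \emph{Proper intersection over $U$.} We claim that $\tilde\sigma^{-1}W$ meets every $(U\cap(X^\circ\times F))\times G$ in codimension $\ge i$. By (1) and induction on $r$, it suffices to treat the locus where all $u_b$ are non-zero. If $\sigma$ is a face of $\id$, the claim is part of the hypothesis on $V$. Otherwise, at each point of this locus, $\tilde\sigma(u)$ is a surjective affine linear function of $v_\sigma$ with values in $G_\sigma$, because $g$ and $\Lambda$ do not vanish on $U$. So the family of maps $\tilde\sigma$ is smooth over $(U\cap(X^\circ\times F))\times G_\sigma$, where $W$ has codimension $\ge i$. The claim follows for general $v$. Together with (2), it gives $\tilde\sigma^*V\in C(U)_r$ for all $\sigma\in\Sigma$.

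\smallskip
(4) \emph{Extendability.} We have $\tilde\sigma\equiv\sigma\bmod g^\mu$. Let $\sigma$ occur in $\psi$. The closure of $\tilde\sigma^{-1}W$ meets the faces properly over $U$ by (3). It does so over $V(g)$ by Lemma \ref{lem:perturb} and Theorem \ref{thm:levine}. So $\tilde\sigma^*V$ has extendable support. If $\sigma$ occurs in $h_j$, then $\widetilde{\delta_j\sigma}=\delta_j\sigma'$ for a $Y$-morphism $\sigma'\equiv\sigma\bmod g^\mu$. The cycle $\widetilde{\delta_j\sigma}{}^*V=\sigma'^*(\delta_j^*V)$ is supported on $\sigma'^{-1}W_j$, which is extendable for the same reasons.

\smallskip
Pulling $V$ back along \eqref{eq:levine}, we obtain in $C(U)$
\[
V=\partial(\tilde h^*V)+\tilde\psi^*V+\sum_j\widetilde{\delta_jh_j}{}^*V .
\]
By (4), every term on the right except the first comes from $C(Y;U)$. So $V$ is a boundary in the cokernel. \qed

\end{document}
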